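\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremZ}{Theorem Z}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PR}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\MM}{\mathcal M}
\newcommand{\FF}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The exponent for long gaps in sieved sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Delete from the integers a bounded number of residue classes modulo each prime $p\le x$, one on average, where a proportion $\rho$ of the primes delete at least one class. We show that the remaining set has a gap of length $x(\log x)^{C(\rho)-o(1)}$, with an explicit $C(\rho)>e^{-1/\rho}$ and $C(1)=\exp(-e^{-\gamma})=0.570\ldots$. Ford, Konyagin, Maynard, Pomerance and Tao obtained an exponent of order $e^{-6/\rho}$, about $1/835$ for $\rho=1$, and named $e^{-1/\rho}$ as the apparent limit of their method. We also show that for small $\rho$ our exponent is best possible up to an absolute constant factor.
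\end{abstract}
\maketitle

\section{Introduction}

A sieve that deletes about one residue class modulo each prime $p\le x$ deletes, somewhere, $\gg x$ consecutive integers. For the sieve of Eratosthenes one can reach $x(\log x)^{1-o(1)}$; see \cite{FGKMT}, and \cite{Fr} for the recent history. Those constructions break down when many primes delete nothing. Ford, Konyagin, Maynard, Pomerance and Tao \cite{FKMPT} were the first to gain a power of $\log x$ in the following general setting. This paper is about the size of that power.

\begin{definition}[Sieving system]
A \emph{sieving system} assigns a set $I_p\subset\Z/p\Z$ to each prime $p$. We call it a \emph{$\rho$-system}, where $0<\rho\le1$, if it has the four properties below.
\begin{itemize}
\item (Non-degenerate) $|I_p|<p$ for all $p$.
\item (Bounded) For some $B$, we have $|I_p|\le B$ for all $p$.
\item (One-dimensional) $\sigma(x):=\prod_{p\le x}(1-|I_p|/p)\sim C_1/\log x$ for some $C_1>0$.
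\item ($\rho$-supported) $\#\{p\le x:I_p\ne\emptyset\}\sim\rho x/\log x$.
\end{itemize}
Put $S_x=\Z\setminus\bigcup_{p\le x}I_p$, and let $J(x)$ be the largest number of consecutive integers outside $S_x$.
\end{definition}

The main theorem of \cite{FKMPT}, in its corrected form, is that $J(x)\ge x(\log x)^{C_0(\rho)-o(1)}$, where
\[
C_0(\rho)=\sup\Big\{\delta\in(0,\tfrac12):\frac{6\cdot10^{2\delta}}{\log(1/(2\delta))}<\rho\Big\}<\tfrac12e^{-6/\rho}.
\]
The remark closing \cite[Section 4]{FKMPT} suggests that no refinement of the method will pass $e^{-1/\rho}$.

Our exponent involves a Buchstab function of dimension $\rho$. For $0<\rho<1$ let $\omega_\rho$ be the continuous solution of
\begin{equation}\label{omega}
\omega_\rho(u)=\frac{e^{\gamma\rho}u^{-\rho}}{\Gamma(1-\rho)}\quad(0<u\le1),\qquad
\big(u^\rho\omega_\rho(u)\big)'=\rho u^{\rho-1}\omega_\rho(u-1)\quad(u>1).
\end{equation}
Set $\Omega(\rho)=\sup_{u>1}\omega_\rho(u)$ and $\Omega(1)=e^\gamma$.

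\begin{theorem}[Main theorem]\label{main}
For every $\rho$-system we have
\[
J(x)\ge x(\log x)^{C(\rho)-o(1)},\qquad\text{where}\quad C(\rho)=\exp\Big(-\frac1{\rho\,\Omega(\rho)}\Big).
\]
Moreover $\Omega(\rho)>1$, and so $C(\rho)>e^{-1/\rho}$, for all $0<\rho\le1$.
\end{theorem}

One might hope for the exponent $1$, or at least for an exponent independent of $\rho$. Neither is true.

\begin{theorem}[Optimality]\label{upper}
There are absolute constants $K,\rho_0>0$ such that for each $0<\rho\le\rho_0$, some $\rho$-system has $J(x)<x(\log x)^{Ke^{-1/\rho}}$ for arbitrarily large $x$.
\end{theorem}

\begin{cor}
Let $C^*(\rho)$ be the largest exponent for which the bound of Theorem \ref{main} holds for all $\rho$-systems. Then
\[
e^{-1/\rho}<C(\rho)\le C^*(\rho)\le Ke^{-1/\rho}\qquad(0<\rho\le\rho_0).
\]
\end{cor}

We do not determine $C^*(\rho)$ exactly. Apart from classical tools, we use one recent result, the quasi-Riemann hypothesis \cite{OAI} (see also \cite{Liu}).

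\begin{theoremZ}
No Dirichlet $L$-function has a zero with real part greater than $7/8$.
\end{theoremZ}

\begin{remark}
Theorem Z enters only through \eqref{primechar}, and any fixed half-plane would serve. Theorem \ref{upper} does not depend on it. Nor does Theorem \ref{main} with the exponent $e^{-1/\rho}$, for which one takes $\Omega_0=1$ and $F_0=1$ in Theorem \ref{second} below.
\end{remark}

\begin{example}
We have $C(1)=0.570\ldots$, against $C_0(1)\approx1/835$. Since $\omega_{1/2}(25/16)=\frac45(1+\log2)e^{\gamma/2}/\sqrt\pi>1.019$, we have $C(1/2)>0.14$, against $C_0(1/2)\approx1/325565$.
\end{example}

\begin{example}
The roots of $n^{11}-2$ modulo $p$ form a $\rho$-system with $\rho=10/11$, and $u=11/10$ gives $C(10/11)>0.44$. So for large $x$ there are $x(\log x)^{0.44}$ consecutive $n$ for which $n^{11}-2$ has a prime factor $p\le x$.
\end{example}

\subsection{Comparison with earlier methods}
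Ford and Gabdullin \cite{FG} obtained the exponent $C_0(1)$, for every $\rho$, when the difference sets $I_p-I_p$ overlap little. This covers polynomial systems. Theorem \ref{upper} shows that some such hypothesis is necessary. Radomskii \cite{Rad} has found $\gg\log X\log\log X$ consecutive $n\le X$ at which a given polynomial is composite. His argument uses prime factors far larger than $\log X$, so it does not bound $J(x)$.

We keep the overall plan of \cite{FKMPT}. A large prime $q$ is spent on a progression of difference $q$ and length $H$ that has survived the smaller primes unusually well, and such progressions are weighted by the reciprocal of their chance of survival. There are three changes.

First, we prove a covering lemma that allows edges of size $(\log x)^{1-\eps}$ and loses only a factor $1+O(\eps)$. It uses the reweighting idea of \cite[Theorem 3]{FGKMT}, but treats one edge at a time. Second, our progressions avoid nearly all primes above $H^{1+\eps}$, where \cite{FKMPT} needs $H^{6+\eps}$. These two changes lead to $e^{-1/\rho}$.

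Third, we make the primes \emph{below} $H$ delete less than their share of the progression. The source of this gain is the oscillation of Buchstab's function, as in Maier's theorem \cite{Maier} and the uncertainty principle of Granville and Soundararajan \cite{GS}. The difficulty is that the favourable progressions are very rare, while the primes $q$ with $I_q\ne\emptyset$ form an arbitrary set of density $\rho$. These progressions must still cover evenly all but a proportion $(\log x)^{-C(\rho)}$ of the survivors. We overcome this by duality and Theorem \ref{rich}, which finds a favourable progression of almost every difference for an arbitrary weight.

\subsection{Notation}
The letters $p,q,\ell$ denote primes, and $\LL=\log x$. We write $P(t)$ for the product of the $p\le t$ with $I_p\ne\emptyset$, and $\sigma(w,z)=\sigma(z)/\sigma(w)$. A subscripted $\E$ is a uniform average. Sums over $h\le H$ or $N\le X$ run over positive integers. Outside Section \ref{sec:upper}, implied constants may depend on the system and on all fixed parameters, and $x$ is large in terms of these. Standard forms of the large sieve and the explicit formula are in \cite{IK}.

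\section{Outline}

Fix $0<\delta<C(\rho)$. Choose $0<\Omega_0<\Omega(\rho)$ and then $0<\eps<1/10$ so that
\begin{equation}\label{choice}
(1-8\eps)\rho\,\Omega_0\log\frac{1-\eps}{\delta}\ge1+3\eps.
\end{equation}
Put
\[
y=\lceil x\LL^\delta\rceil,\qquad w=\LL^{100},\qquad z=x/\LL,\qquad\theta=\sigma(w,z)\sim\frac{\log w}{\LL}.
\]
We seek $b$ with $(S_x+b)\cap[1,y]=\emptyset$. By the Chinese Remainder Theorem we may choose $b$ separately modulo each prime. For the same reason, translating the $I_p$ only translates $S_x$, so we assume that every nonempty $I_p$ contains $0$.

A \emph{scale} is a pair $(Q,H)$ with
\[
Q=\tfrac x2(1+\eps)^{-j}\quad(j=0,1,\dots),\qquad H=\lceil y/(\eps Q)\rceil\le\LL^{1-\eps}.
\]
There are $O(\log\LL)$ scales, and each has $H\ge\LL^\delta$. The intervals $(Q/(1+\eps),Q]$ are disjoint and lie in $(z,x/2]$. Also
\begin{equation}\label{scales}
\sum_{(Q,H)}\frac1{\log H}\sim\frac1{\log(1+\eps)}\log\frac{1-\eps}\delta.
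\end{equation}

We choose $b$ in three stages.
\begin{enumerate}
\item (Small primes) Choose $b$ modulo $P(w)$ so that certain weighted progressions cover almost every survivor well.
\item (Greedy stage) Choose $b$ at random modulo the primes in $(w,z]$. Then use the covering lemma to choose $b$ modulo the primes in $(z,x/2]$.
\item (Clean up) Remove each remaining integer with its own prime in $(x/2,x]$.
\end{enumerate}
The last stage has $\sim\rho x/(2\LL)$ primes available. It therefore suffices to find $b$ with
\begin{equation}\label{goal}
|(S_{x/2}+b)\cap[1,y]|=o(x/\LL).
\end{equation}
Section \ref{sec:greedy} reduces \eqref{goal} to a construction of weights. Section \ref{sec:conc} reduces that to a problem modulo $P(H)$, which is solved in Section \ref{sec:rich}. Theorem \ref{upper} is proved in Section \ref{sec:upper}, and the covering lemma in the appendix.

\section{Greedy sieving}\label{sec:greedy}

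Call an integer $m$ \emph{resonant} if
\[
\sum_{w<p\le z}\frac{1_{m\bmod p\,\in\, I_p-I_p}}{p}>\LL^{-20}.
\]
Zero is resonant, and $-m$ is resonant whenever $m$ is.

\begin{lemma}\label{resonant}
At most $x^{4/5}$ integers $m$ with $|m|\le y$ are resonant.
\end{lemma}

\begin{proof}
For resonant $m$ there is $Z=2^iw\le z$ such that $m\in I_p-I_p$ for at least $Z^{3/4}$ primes $p\in(Z,2Z]$. Fix $Z$, and let $r\ge1$ be maximal with $(2Z)^r\le y$, so that $(2Z)^r\ge y^{1/2}$. Count pairs consisting of an $m$ and an ordered $r$-tuple of distinct primes in $(Z,2Z]$ with $m\in I_p-I_p$ for each. There are at most $Z^r\cdot4yB^{2r}/Z^r$ pairs, and each $m$ under consideration lies in at least $(Z^{3/4}/2)^r$ of them. So the number of these $m$ is at most $4y(2B^2Z^{-3/4})^r\le4y(2Z)^{-r/2}\le4y^{3/4}$. Now sum over $Z$.
\end{proof}

\begin{theorem}[First reduction]\label{first}
Let $(Q,H)$ be a scale. There is a set $\QQ$ of primes $q\in(Q/(1+\eps),Q]$ with $I_q\neq\emptyset$, none dividing a resonant integer in $[1,y]$, and there are $P(w)$-periodic functions $\lambda_q:\Z\to[0,x^{o(1)}]$, $q\in\QQ$, with the following properties.
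\begin{itemize}
\item[(i)] For all $q\in\QQ$ and $b\in\Z$, we have $\sum_{-QH<n\le y}\lambda_q(n-b)\le(1+2\eps)QH$.
\item[(ii)] For all $t\in S_w$ outside $O(P(w)\LL^{-3})$ residue classes modulo $P(w)$,
\begin{equation}\label{degree}
\sum_{q\in\QQ}\sum_{h\le H}\lambda_q(t-hq)\ge(1-5\eps)\,\eps\rho\,\Omega_0\,\theta\,\frac{QH}{\log H}.
\end{equation}
\end{itemize}
\end{theorem}

\begin{lemma}[Covering lemma]\label{cover}
Fix $0<\eps<1$, and let $k=\LL^{1-\eps}$ and $1/\LL\le\theta\le1$. Let $V$ be a set of size at most $x\LL$ with a reflexive symmetric relation ``close'', each element being close to at most $x^{4/5}$ elements. Call a subset \emph{separated} if no two distinct members are close. Let $\mathbf U\subset V$ be random, with
\begin{equation}\label{indep}
\PR(A\subset\mathbf U)=(1+O(\LL^{-18}))\theta^{|A|}\qquad(A\text{ separated},\ |A|\le2k).
\end{equation}
Let $\mathbf e_1,\dots,\mathbf e_s$, with $s\le x$, be random separated sets of size at most $k$. Suppose that for all $i$, all $v\in V$ and all $v'\ne v$,
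\begin{gather}
\PR(v\in\mathbf e_i)\le x^{-9/10},\qquad\sum_i\PR(v,v'\in\mathbf e_i)\le x^{-9/10},\label{sparse}\\
d(v):=\sum_i\PR(v\in\mathbf e_i)\ge(1+3\eps)\theta.\label{deg}
\end{gather}
Then there are a value $U$ of $\mathbf U$ and sets $e_i$, each empty or a value of $\mathbf e_i$, with $|U\setminus\bigcup_ie_i|\ll x/\LL^2$.
\end{lemma}

\begin{proof}[Deduction of \eqref{goal} from Theorem \ref{first}]
By averaging, fix $b$ modulo $P(w)$ so that all but $y/\LL^2=o(x/\LL)$ of the $v\in(S_w+b)\cap[1,y]$ satisfy \eqref{degree}, with $t=v-b$, at every scale. Let $V$ be the set of $v$ that do. Call $v,v'$ close if $v-v'$ is resonant.

Choose $b$ uniformly modulo the primes in $(w,z]$, and let $\mathbf U$ be the part of $V$ that survives them. If $A\subset V$, the set $A-I_p\subset\Z/p\Z$ has size between $|A||I_p|-BN_p$ and $|A||I_p|$, where $N_p$ counts pairs of distinct elements of $A$ with difference in $I_p-I_p$. For separated $A$ with $|A|\le2k$ we get
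\[
\PR(A\subset\mathbf U)=\prod_{w<p\le z}\Big(1-\frac{|A-I_p|}p\Big)=\theta^{|A|}\exp\big(O(k^2/w+k^2\LL^{-20})\big),
\]
which is \eqref{indep}.

For $q\in\QQ$ at scale $(Q,H)$, choose $n\in(-QH,y]$ with probability $\lambda_q(n-b)/((1+2\eps)QH)$, and put $\mathbf e_q=V\cap\{n+hq:1\le h\le H\}$. By (i) these probabilities sum to at most $1$. With the remaining probability let $\mathbf e_q=\emptyset$.

The set $\mathbf e_q$ is separated, and $\PR(v\in\mathbf e_q)\le x^{-1+o(1)}$. Distinct $v,v'$ can both lie in $\mathbf e_q$ only if $q\mid v-v'$, which holds for at most one $q>z$. This gives \eqref{sparse}. Summing \eqref{degree} over the scales, and using \eqref{scales} and \eqref{choice}, gives \eqref{deg}.

Apply Lemma \ref{cover}. Fix $b$ modulo the primes in $(w,z]$ so that $\mathbf U=U$. For each nonempty $e_q$, let $b\bmod q$ be the class containing $e_q$. Since $0\in I_q$, this deletes $e_q$, and \eqref{goal} follows.
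\end{proof}

\section{Concentration of the weights}\label{sec:conc}

Here we deal with the primes in $(H,w]$. The smaller primes are handled by the next statement.

\begin{theorem}[Second reduction]\label{second}
Fix $A,C\ge1$ and $\Omega_0<\Omega(\rho)$. Let $H$ be large, $W=P(H)$ and $G=(\Z/W\Z)^\times$. Let $f$ be a probability measure on $G$ with $f(a)\le C/|G|$ for all $a$. Then there is $F_0:\Z/W\Z\times G\to[0,\infty)$, with $\E_nF_0(n,a)=1$ for every $a$, such that
\begin{equation}\label{F0}
\sum_{a\in G}f(a)\,\E_{h\le H}F_0(t-ha,a)\ge\Omega_0
\end{equation}
for all but at most $WH^{-A}$ elements $t\in G$.
\end{theorem}

Fix a scale $(Q,H)$, and a smooth $\Upsilon:\mathbb R\to[0,1]$ that equals $1$ on $[0,1]$ and is supported in $(-1,2)$. We need two lemmas.

\begin{lemma}\label{sieve}
Let $\MM$ be a set of primes in $(H^{1+\eps},w]$. For $p\in\MM$ let $g_p:\Z/p\Z\to[0,1]$ satisfy $\sum_r(1-g_p(r))\ll H$. Let $d\le x^{1/10}$ have no prime factor in $\MM$, and let $\mathcal N$ be an interval of length at least $x^{1/2}$. Then
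\begin{align}
\sum_{n\in\mathcal N,\ n\equiv a\,(d)}\ \prod_{p\in\MM}g_p(n)&\le(1+o(1))\frac{|\mathcal N|}d\prod_{p\in\MM}\E_rg_p(r),\label{s1}\\
\sum_{Q/2<q\le Q,\ q\equiv a\,(d)}\ \prod_{p\in\MM}g_p(q)&\ll\frac Q{\phi(d)\LL}\prod_{p\in\MM}\E_{r\ne0}\,g_p(r).\label{s2}
\end{align}
\end{lemma}

\begin{proof}
Both sides are linear in each $g_p$, so we may assume that $g_p$ is $\{0,1\}$-valued with $O(H)$ zeros. Suppose $\nu(p)$ classes modulo each $p$ are removed from $N$ consecutive integers. The arithmetic large sieve leaves at most $(N+R^2)/\Sigma$ of them, where
\[
\Sigma=\sum_{m\le R}\mu^2(m)\prod_{p\mid m}\frac{\nu(p)}{p-\nu(p)}\ge\Big(1-\sum_p\frac{\nu(p)\log p}{p\log R}\Big)\prod_p\Big(1-\frac{\nu(p)}p\Big)^{-1}
\]
by Markov's inequality. Take $R=x^{1/10}$. The sum over $p$ is $o(1)$ because $H\log w=o(\LL)$, and \eqref{s1} follows. For \eqref{s2}, also remove the multiples of each $p\le x^{1/40}$ with $p\nmid d$. The sum over $p$ is then at most $1/4+o(1)$.
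\end{proof}

\begin{lemma}\label{char}
There is $c=c(\eps)\in(0,\eps)$ with the following property. For all $p>H^{1+\eps}$ outside a set with $\sum1/p=o(1)$, all nonprincipal $\chi\bmod p$ and all $h\le H$,
\[
\sum_{j\in\Z}\Upsilon\Big(\frac{j+h}H\Big)\chi(j)\ll p^{1/2-c}.
\]
\end{lemma}

\begin{proof}
We use Linnik's large sieve argument. Let $r=\lceil10/\eps\rceil$ and $c=1/(10r)$. For $Z^{\eps/5}\le N\le2Z$, the multiplicative large sieve and the divisor bound give
\[
\sum_{Z<p\le2Z}\ \sum_{\chi\ne\chi_0}\Big|\sum_{n\le N}\chi(n)\Big|^{2r}\le N^{2r}Z^{o(1)}.
\]
So at most $Z^{1/5+o(1)}$ of these primes have an inner sum exceeding $NZ^{-c}$. Let $N$ run through a geometric progression of ratio $1+Z^{-c}$, and use periodicity for $N>p$. For all but $O(Z^{1/2})$ primes in $(Z,2Z]$ we obtain $\sum_{n\le N}\chi(n)\ll Np^{-c}+p^{\eps/5}$ for all $N$ and all $\chi\ne\chi_0$.

By Poisson summation, the sum in the lemma has modulus
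\[
\frac H{\sqrt p}\Big|\sum_{n\in\Z}\overline\chi(n)e^{2\pi inh/p}\,\widehat\Upsilon(nH/p)\Big|.
\]
The coefficient of $\overline\chi(n)$ is a Schwartz function of $nH/p$, uniformly in $h\le H$. Partial summation gives the bound $O(p^{1/2-c}+Hp^{\eps/5-1/2})$, which suffices since $H\le p^{1-\eps/2}$.
\end{proof}

\begin{proof}[Deduction of Theorem \ref{first} from Theorem \ref{second}]
\emph{The weights.} Let $\MM$ be the set of $p\in(H^{1+\eps},w]$ with $I_p\ne\emptyset$ that are not exceptional in Lemma \ref{char}. Call $r\in(\Z/p\Z)^\times$ \emph{generic} if $jr\notin I_p-I_p$ for $1\le j\le3H$. All but $O(H)$ classes are generic. Put
\[
T_p(n,r)=\sum_{\alpha\in I_p}\sum_{j\in\Z}\Upsilon(j/H)1_{n+jr\equiv\alpha\ (p)},\qquad\beta_p=\E_nT_p(n,r)\ll H/p.
\]
The number $\beta_p$ does not depend on $r$. For generic $r$ at most one term of $T_p$ is nonzero, so $0\le T_p\le1$. Define
\[
F_p(n,r)=\frac{1-T_p(n,r)}{1-\beta_p}\quad(r\text{ generic}),\qquad F_p(n,r)=1\quad\text{otherwise}.
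\]

Start with all $q\in(Q/(1+\eps),Q]$ having $I_q\ne\emptyset$. Discard those dividing a resonant integer in $[1,y]$; by Lemma \ref{resonant} there are at most $x^{4/5}$. Discard also those for which the sum of $1/p$, over $p\in\MM$ with $q\bmod p$ not generic, exceeds $H^{-\eps/2}$. By Brun--Titchmarsh this sum is $\ll\sum_{p\in\MM}H/p^2\ll H^{-\eps}$ on average. The remaining set $\QQ$ therefore satisfies
\begin{equation}\label{Qsize}
|\QQ|\sim\frac{\eps\rho\,Q}{(1+\eps)\LL},\qquad
\prod_{\substack{p\in\MM\\q\bmod p\text{ generic}}}\Big(1-\frac{|I_p|}p\Big)^{-1}\sim\frac{\log w}{(1+\eps)\log H}\quad(q\in\QQ).
\end{equation}

For $a\in G$ let $N(a)$ count the $q\in\QQ$ with $q\equiv a\pmod W$. Put $N_0=|\QQ|/|G|$ and $N'(a)=\max(N(a)-\eps N_0,0)$. Then $\sum_aN'(a)\ge(1-\eps)|\QQ|$. Also $N'(a)\ll N_0$ by Brun--Titchmarsh, because $W=x^{o(1)}$. Take $F_0$ from Theorem \ref{second}, with $f$ proportional to $N'$ and $A=3/\delta$, and set
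\[
\lambda_q(n)=F_0(n,q)\prod_{p\in\MM}F_p(n,q).
\]
Then $\lambda_q\le W\prod_p(1-\beta_p)^{-1}=e^{O(H)}=x^{o(1)}$. Property (i) follows from \eqref{s1}, applied in each class modulo $W$, since $y\le\eps QH$.

\emph{One prime.} Fix $h\le H$, and let $t$ be uniform in $(\Z/p\Z)\setminus I_p$, independently for $p\in\MM$. Put $\widetilde F_p(t,r)=(1-|I_p|/p)F_p(t-hr,r)$ for generic $r$, and $\widetilde F_p(t,r)=1$ otherwise. For generic $r$, the function $t\mapsto F_p(t-hr,r)$ has mean $1$ on $\Z/p\Z$ and vanishes on $I_p$. Hence $\E_t\widetilde F_p(t,r)=1$ for all $r$.

Let $m$ be a real function on $(\Z/p\Z)^\times$ with $m\ll1/p$. We claim that $\Delta(t)=\sum_rm(r)(\widetilde F_p(t,r)-1)$ satisfies
\begin{equation}\label{incr}
\E\Delta=0,\qquad\Delta\ll H/p,\qquad\E\Delta^2\ll p^{-1-2c}.
\end{equation}
We may suppose $m$ is supported on generic classes. For $t\notin I_p$ we then have
\[
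\Delta(t)=\kappa-\frac{1-|I_p|/p}{1-\beta_p}\sum_{\alpha\in I_p}\sum_{j\ne0}\Upsilon\Big(\frac{j+h}H\Big)m\Big(\frac{\alpha-t}j\Big),
\]
where $\kappa\ll H/p$ is independent of $t$. This gives the second bound. As a function of $\alpha-t\in(\Z/p\Z)^\times$, the inner sum is a multiplicative convolution. By Parseval and Lemma \ref{char} its variance is $\ll p^{1-2c}p^{-2}$. This gives the third bound.

\emph{All primes.} Fix also $a\in G$, and reveal $t\bmod p$ for $p\in\MM$ in increasing order. The sequences
\[
\Pi_p=\prod_{p'\in\MM,\ p'\le p}\E_{r\ne0}\widetilde F_{p'}(t,r),\qquad
D_p=\frac1{N_0}\sum_{\substack{q\in\QQ\\q\equiv a\,(W)}}\ \prod_{p'\in\MM,\ p'\le p}\widetilde F_{p'}(t,q)
\]
are martingales starting from $1$ and $N(a)/N_0$. Stop both as soon as $\Pi_p>2$.

Suppose they have not stopped before $p$. Apply \eqref{s2} with $d=Wp$ and $g_{p'}=(1-\beta_{p'})\widetilde F_{p'}(t,\cdot)$ for $p'<p$. It shows that each class $q\equiv r\pmod p$ contributes $O(1/p)$ to the current value of $D$. So the next increment of either martingale has the form $\Delta$ above.

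Freedman's inequality \cite{Freedman} implies that a martingale whose increments and total conditional variance are at most $\kappa$ moves by $\eps$ or more with probability at most $2\exp(-\eps^2/(4\kappa))$. By \eqref{incr} we may take $\kappa\ll H^{-c}$. Thus, with probability $1-O(\LL^{-3})$, no stopping occurs and
\begin{equation}\label{success}
\sum_{q\in\QQ,\ q\equiv a\,(W)}\ \prod_{p\in\MM}\widetilde F_p(t,q)\ge N'(a).
\end{equation}

\emph{Conclusion.} Every $t\in S_w$ is coprime to $W$. Fix a class $t\bmod W$ satisfying \eqref{F0}; the excluded classes have density at most $\LL^{-3}$. Give the pair $(a,h)$ the weight $F_0(t-ha,a)N'(a)$. The total weight is at least $(1-\eps)\Omega_0H|\QQ|$. By Markov's inequality, with probability $1-O(\LL^{-3})$ the pairs failing \eqref{success} carry at most a proportion $\eps$ of it. In that event, by \eqref{Qsize}, the left side of \eqref{degree} is at least
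\[
(1-o(1))(1-\eps)^2\,\Omega_0H\cdot\frac{\eps\rho\,Q}{(1+\eps)\LL}\cdot\frac{\log w}{(1+\eps)\log H}.
\]
This proves (ii).
\end{proof}

\section{Finding rich progressions}\label{sec:rich}

In this section $\PP$ is any set of primes of relative density $\rho$. Let $v(H)=\prod_{p\in\PP,\,p\le H}(1-1/p)$, and let $\Phi(X,H)$ count the $N\le X$ with no prime factor in $\PP\cap[1,H]$.

\begin{lemma}\label{buchstab}
If $0<\rho<1$, then $\Phi(H^u,H)\sim\omega_\rho(u)H^uv(H)$ for each fixed $u>0$, and $\Omega(\rho)>1$. Also $\liminf_{\rho\to1^-}\Omega(\rho)\ge e^\gamma$.
\end{lemma}

\begin{proof}
Wirsing's theorem \cite{Wirsing} says that a multiplicative $f$ with values in $[0,1]$ and mean $\tau>0$ on the primes has
\[
\sum_{N\le X}f(N)\sim\frac{e^{-\gamma\tau}}{\Gamma(\tau)}\frac X{\log X}\prod_{p\le X}\sum_{j\ge0}\frac{f(p^j)}{p^j}.
\]
With $\tau=1-\rho$ this gives $\Phi(X,X)\sim\omega_\rho(1)Xv(X)$. Since $v(H^u)\sim u^{-\rho}v(H)$, the case $u\le1$ follows.

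For $X=H^u$ with $u>1$, use Buchstab's identity
\[
\Phi(X,H)=\Phi(X,X)+\sum_{p\in\PP,\ H<p\le X}\Phi(X/p,p-1)
\]
and induct on $\lceil u\rceil$. The primes $p>X^{1-\eta}$ contribute $O(\eta^{(1-\rho)/2}Xv(X))$, because $v(Y)/v(X)\ll(\log X/\log2Y)^{(1+\rho)/2}$ for $1\le Y\le X$. Writing $p=X^{1/s}$ and letting $\eta\to0$, we find
\[
\frac{\Phi(X,H)}{Xv(X)}\to\omega_\rho(1)+\rho\int_1^us^{\rho-1}\omega_\rho(s-1)\,ds=u^\rho\omega_\rho(u).
\]
The convergence is locally uniform, as the induction requires, since the left side is monotone in $u$ for fixed $X$.

The fundamental lemma of the sieve gives $\omega_\rho(u)=1+O(1/u)$, so $u^\rho(\omega_\rho(u)-1)\to0$. If $\Omega(\rho)\le1$, then by \eqref{omega} this function is nonpositive and nonincreasing on $[2,\infty)$, and so vanishes there. Using \eqref{omega} twice more gives $\omega_\rho=1$ on $(0,1)$, which is false.

Finally, for $1<u\le2$ we have $\omega_\rho(u)\ge\rho e^{\gamma\rho}(u-1)^{1-\rho}/(u\,\Gamma(2-\rho))$. This tends to $e^\gamma/u$ as $\rho\to1$.
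\end{proof}

\begin{theorem}[Rich progressions]\label{rich}
Fix $A\ge1$ and $\Omega_0<\Omega(\rho)$. Let $W=\prod_{p\in\PP,\,p\le H}p$ and $G=(\Z/W\Z)^\times$. Let $\psi:\Z/W\Z\to[0,H^A]$ have mean $1$ and vanish outside $G$. Then
\[
\max_n\ \E_{h\le H}\,\psi(n+ha)\ge\Omega_0
\]
for all but $o(|G|)$ elements $a\in G$ as $H\to\infty$, uniformly in $\psi$.
\end{theorem}

\begin{proof}[Deduction of Theorem \ref{second}]
Let $D(t)$ be the left side of \eqref{F0}. The form
\[
\E_{t\bmod W}\,\psi(t)D(t)=\sum_af(a)\,\E_n\Big(F_0(n,a)\,\E_{h\le H}\psi(n+ha)\Big)
\]
is bilinear in $\psi$ and $F_0$, which range over compact convex sets. Apply Theorem \ref{rich} with a slightly larger $\Omega_0$. For each $\psi$, concentrating $F_0(\cdot,a)$ at a maximizing $n$ makes the form at least $\Omega_0$. By the minimax theorem, one $F_0$ achieves this for every $\psi$. If \eqref{F0} failed on more than $WH^{-A}$ elements of $G$, the normalized indicator of that set would be an admissible $\psi$, and would give a contradiction.
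\end{proof}

\begin{proof}[Proof of Theorem \ref{rich}]
It suffices to prove the conclusion for an average of translates of $\psi$. In particular, we may remove primes from $W$ by averaging over the corresponding coordinates. By the last part of Lemma \ref{buchstab} we may thus assume $\rho<1$.

Fix $u>1$ and $\eta>0$ with $\omega_\rho(u)>\Omega_0+4\eta$. Put
\[
c=\tfrac1{30},\qquad S=H^{\min(1,u-1)/2},\qquad L=S^{c/10},\qquad\tau=S^{-c/2}.
\]
Remove from $W$ the primes in $(L,2L]\cup(S,2S]$. This changes $\phi(W)/W$ by a factor $1+o(1)$. From now on, means and probabilities in $a$ are over $G$.

For a character $\chi$ of $G$, let $\deg\chi$ be the number of primes dividing its conductor $d$. For $\chi\ne\chi_0$, Theorem Z and the explicit formula give $\sum_{n\le Y}\chi^*(n)\Lambda(n)\ll Y^{7/8}\log^2(dY)$, where $\chi^*$ is the primitive character inducing $\chi$. Since $\log d\le\deg\chi\cdot\log H$, we have
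\begin{equation}\label{primechar}
\big|\E_{Y<\ell\le2Y}\chi(\ell)\big|\le Y^{-c}\qquad\text{if }Y\in\{L,S\}\text{ and }1\le\deg\chi\le Y^c.
\end{equation}

\emph{Step 1: smoothing.} For $t>0$ let $\xi_t\in G$ be random, its components at the primes $p\mid W$ being independently $1$ with probability $e^{-t}$ and uniform otherwise. The operators $\mathcal T_tf(a)=\E f(a\xi_t)$ form a semigroup, with $\mathcal T_t\chi=e^{-t\deg\chi}\chi$.

We use an entropy decrement, as in \cite{Tao}. Let $\varphi_t=\frac{\phi(W)}W\mathcal T_t\psi$, which has mean $1$ on $G$. The quantity $\E\varphi_t\log\varphi_t$ is nonincreasing in $t$ and lies in $[0,A\log H]$. So for some $t\in[1/\log H,2/\log H]$ it drops by $O(\tau\log^2H)$ between $t$ and $t+\tau/2$. With $\xi=\xi_{\tau/2}$, this drop equals the relative entropy
\[
\E_{a,\xi}\ \varphi_t(a\xi)\log\frac{\varphi_t(a\xi)}{\varphi_{t+\tau/2}(a)}.
\]
Pinsker's inequality gives $\E|\varphi_t(a\xi)-\varphi_{t+\tau/2}(a)|\ll\tau^{1/2}\log H$. The quotient of two independent copies of $\xi$ is distributed as $\xi_\tau$. Hence $\psi_1=\mathcal T_t\psi$ satisfies
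\begin{equation}\label{stable}
\E\,|\psi_1(a\xi_\tau)-\psi_1(a)|\ll\tau^{1/2}\log^2H.
\end{equation}

Extend $\psi_1$ by zero outside $G$. An average over $(\Z/p\Z)^\times$ is at most $p/(p-1)$ times the average over $\Z/p\Z$. So $\psi_1$ is at most $\prod_{p\mid W}(1+t/(p-1))=1+o(1)$ times an average of translates of $\psi$. It is therefore enough to find progressions on which $\psi_1$ has mean at least $\Omega_0+\eta/2$.

\emph{Step 2: a set of good differences that is not too small.} For $a\in G$ put
\[
g_X(a)=\frac1X\sum_{N\le X}\psi_1(aN).
\]
We claim that there is $X$ with $H^u\le X\le H^{O(1)}$ for which
\begin{equation}\label{notsmall}
\PR\big(g_X(a)>\Omega_0+2\eta\big)\gg L^{-2}.
\end{equation}

Let $f_0=g_{H^u}$. By Lemma \ref{buchstab}, $\Omega_0+3\eta\le\E f_0\ll\log H$. The danger is that this mean comes from a very small set. To spread the mass gradually, define
\[
f_{j+1}(a)=\E_{L<\ell\le2L}f_j(a\ell),\qquad m_j(R)=\E f_j1_{f_j>R}.
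\]
The function $f_0$ is the image under $\mathcal T_{1/\log H}$ of a function bounded by $H^A$. By \eqref{primechar} and Parseval,
\[
\|f_j-\E f_0\|_2\le H^A\max\big(L^{-cj},\exp(-L^c/\log H)\big).
\]
This is at most $1$ for some $j=j_0\ll1$. Hence $m_{j_0}(L)\le\E f_{j_0}^2/L=o(1)$.

There are at most $L$ primes in $(L,2L]$. So the part of $f_{j+1}$ coming from $f_j1_{f_j>L^2}$ is everywhere either zero or greater than $L$, and $m_j(L^2)\le m_{j+1}(L)$. It follows that
\[
\eta\le m_0(\Omega_0+2\eta)\le\E f_01_{\Omega_0+2\eta<f_0\le L}+\sum_{j<j_0}\E f_j1_{L<f_j\le L^2}+o(1).
\]
One of the terms on the right is $\gg1$. If it is the first, \eqref{notsmall} holds with $X=H^u$. Otherwise $\PR(f_j>L)\gg L^{-2}$ for some $j<j_0$. Take $X=H^u(2L)^j$. An integer up to $X$ has $O(\log^jH)$ representations as $N\ell_1\cdots\ell_j$, so $f_j\ll(\log H)^{2j}g_X$. Again \eqref{notsmall} follows.

\emph{Step 3: almost all differences.} Let $E$ be the set in \eqref{notsmall}. Let $\mathcal B$ be the set of $a$ such that $g_X(a/s)\le\Omega_0+\eta$ for every prime $s\in(S,2S]$. Choose $a$, $\xi_\tau$ and such a prime $s$ independently at random. The bound \eqref{stable} passes from $\psi_1$ to $g_X$, so
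\[
\PR(a\in E,\ a\xi_\tau s\in\mathcal B)\le\PR\big(|g_X(a\xi_\tau)-g_X(a)|\ge\eta\big)\ll S^{-c/4}\log^2H.
\]
On the other hand, $|\E\chi(\xi_\tau s)|\le S^{-c}$ for every $\chi\ne\chi_0$. This follows from \eqref{primechar} if $\deg\chi\le S^c$, and from the factor $e^{-\tau\deg\chi}$ otherwise. So the probability on the left is $\PR(E)\PR(\mathcal B)+O(S^{-c})$. Therefore
\[
\PR(\mathcal B)\ll L^2S^{-c/4}\log^2H=o(1).
\]

Finally let $a\notin\mathcal B$, and take $s$ with $g_X(a/s)>\Omega_0+\eta$. Then
\[
\sum_{-sH<M\le X}\E_{h\le H}\,\psi_1(aM/s+ha)\ge\sum_{N\le X}\psi_1(aN/s)>(\Omega_0+\eta)X.
\]
Since $sH=o(X)$, some $n=aM/s$ gives a mean of at least $\Omega_0+\eta/2$.
\end{proof}

Together with the appendix, this completes the proof of Theorem \ref{main}.

\section{A system with short gaps}\label{sec:upper}

We now prove Theorem \ref{upper}. In this section $\rho$ is small, implied constants are absolute unless marked, and $x$ is large in terms of $\rho$. Most of the sieving will be done by random sets $I_p$, which contain far more randomness than the choice of $b$ can exploit. Near $x$ we use structured sets that are hardly more useful than a single class.

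\subsection{The construction}
Let $c_0$ be the absolute constant of Lemma \ref{lines}. Put
\[
\eps=\rho^{1/c_0},\qquad B=1+\lceil\rho^{-1}\eps^{-2}\rceil,\qquad\rho_B=\frac{1-\rho}{B-1},\qquad\rho_1=\rho-\rho_B.
\]
Choose disjoint sets of primes $\PP_1,\PP_B$ with counting functions $\rho_1\pi(t)+O_\rho(1)$ and $\rho_B\pi(t)+O_\rho(1)$. We will take $I_p=\{0\}$ on $\PP_1$, $|I_p|=B$ on $\PP_B$, and $I_p=\emptyset$ elsewhere.

Discard finitely many primes so that $|I_p|\le p/2$ always, and $\sigma(t)/\sigma(t')\le2\log t'/\log t$ for $2\le t\le t'$. As $\rho_1+B\rho_B=1$, we get a $\rho$-system. The fundamental lemma \cite[Theorem 2.5]{HR} then gives the following.

\smallskip
\noindent(FL) \emph{Let $2\le t\le Y$. Remove $|I_p|$ classes modulo $p$ from an interval of length $Y$, for each $p$ in some set of primes up to $t$. Then $(1+O(\log t/\log Y))\,Y\prod_p(1-|I_p|/p)$ integers remain.}
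\smallskip

Let $\delta=Ke^{-1/\rho}<1$, where $K\ge10$ is to be chosen. Let $x$ run through a rapidly increasing sequence with $x_{j-1}\le\log\log x_j$. For each such $x$ put
\[
y=\lfloor x(\log x)^\delta\rfloor,\qquad z=y/\log^{10}y,\qquad m=\prod_{p\le\sqrt{\log x}}p,
\]
and let $I_p=\{0,m,\dots,(B-1)m\}$ for $p\in\PP_B\cap(z,x]$. For all other $p\in\PP_B$, let the $I_p$ be independent uniformly random sets of size $B$. We reveal their elements one at a time, in increasing order of $p$. Each element falls in a given set of $r$ classes with conditional probability at most $2r/p$.

The next two lemmas hold with probability $1-o(1)$, uniformly in the earlier terms of the sequence. If the sequence grows fast enough, some outcome therefore satisfies both at every $x_j$. Both lemmas use the large sieve inequality
\begin{equation}\label{LS}
\sum_{p\le2Z}p\sum_{\alpha\bmod p}\Big(|R\cap(\alpha+p\Z)|-\frac{|R|}p\Big)^2\le(Y+4Z^2)|R|\qquad(R\subset[1,Y]).
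\end{equation}

\subsection{Counting survivors}
Let $\PP^*(Y)$ consist of the primes of $\PP_1$ up to $Y^{1/2}$ and those of $\PP_B$ up to $Y^{1-\eps}$.

\begin{lemma}\label{count}
With probability $1-o(1)$ the following holds for all integers $Y\in[\frac12(\log x)^\delta,y]$, all $n$, and all $a$ with no prime factor up to $Y$. The number of $h\le Y$ with $n+ah\notin I_p$ for every $p\in\PP^*(Y)$ is $(1+O(\rho))\sigma(Y)Y$.
\end{lemma}

\begin{proof}
Sieve by the primes of $\PP^*(Y)$ in order. Let $R_p$ be the set of $h$ remaining just before $p$, and let $V_p$ be the product of $1-|I_{p'}|/p'$ over these primes $p'\le p$. Put
\[
\Delta(p,\alpha)=\#\{h\in R_p:n+ah\equiv\alpha\ (p)\}-|R_p|/p.
\]
Consider the number of survivors divided by the current product. By (FL) it is $(1+O(\eps))Y$ after the primes up to $Y^\eps$. A later prime $p$ changes it by $-\sum_{\alpha\in I_p}\Delta(p,\alpha)/V_p$. The final product is $(1+O(\rho))\sigma(Y)$, so we must show that these changes total $O(\rho Y)$.

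By (FL), used as an upper bound when $p>Y^{1/2}$,
\begin{equation}\label{triv}
\frac{\Delta(p,\alpha)}{V_p}\ll\frac{Y\log p}{p\log Y}\quad(p\le2Y^{2/3}),\qquad\frac{\Delta(p,\alpha)}{V_p}\ll\frac Y{\eps p}\quad(p\le Y^{1-\eps}).
\end{equation}
So $\PP_1$ contributes $O(\rho Y)$.

For $\PP_B$, consider a dyadic range $(Z,2Z]$ with $Y^\eps\le Z\le Y^{1-\eps}$, and put $U=\min(Z,Y/Z)$. Split its primes into $O(U^{1/4})$ runs, within each of which $R_p$ changes by at most $YU^{-1/4}$ elements. Apply \eqref{LS} and Cauchy--Schwarz to the first set in each run. In every outcome this gives
\[
\sum_p\sum_{\alpha\bmod p}|\Delta(p,\alpha)|\ll U^{1/4}\big(Z(Y+Z^2)Y\big)^{1/2}+ZYU^{-1/4}\ll ZYU^{-1/4}.
\]
Call $(p,\alpha)$ \emph{uneven} if $|\Delta(p,\alpha)|>U^{-1/8}Y/Z$. There are $O(Z^2U^{-1/8})$ uneven pairs. Elements $\alpha\in I_p$ that are not uneven contribute $o(Y)$ in all.

For fixed $n,a$, the conditional probabilities of drawing an uneven element sum to at most some $\mu\ll BZU^{-1/8}$. So for $r\gg_\rho Z/\log Z$, the probability of drawing at least $r$ of them is at most $(e\mu/r)^r\le U^{-r/10}$. Only the residues of $n,a$ modulo the primes of $\PP^*(Y)$ up to $2Z$ matter.
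\begin{itemize}
\item If $Z\le Y^{2/3}$, there are at most $e^{5\rho Z}$ choices of these residues, and $U\ge Z^{1/2}$. Take $r=200\rho Z/\log Z$.
\item If $Z>Y^{2/3}$, there are at most $e^{5\rho\eps^2Z}$ choices, and $U\ge Z^\eps$. Take $r=200\rho\eps Z/\log Z$.
\end{itemize}
In either case, with probability $1-O(e^{-\rho\eps^2Z})$, fewer than $r$ uneven elements are drawn for all $n,a$. These failure probabilities sum to $o(1)$ over $Y$ and $Z$. By \eqref{triv} the uneven elements contribute $O(\rho Y/\log Y)$ per range, as required.
\end{proof}

\begin{lemma}\label{lines}
There is an absolute $c_0\in(0,1)$ such that the following holds with probability $1-o(1)$. Let $b\in\Z$, let $Q\in[y^{1/2}/2,z]$ be a power of $2$, and put $H=y/Q$. Then one can delete $O(y/\log^3y)$ elements from $(S_{y^{1/4}}+b)\cap[1,y]$ so that every residue class modulo a prime in $(Q,2Q]$ contains
\[
\ll H\sigma(H)(\log H/\log y)^{c_0}
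\]
of the remaining elements.
\end{lemma}

\begin{proof}
Call such a class a \emph{line}. For $H>y^{1/20}$ the claim follows from (FL), so assume $\log^{10}y\le H\le y^{1/20}$.

Let $Z$ run through $H^2,2H^2,4H^2,\dots$ while $2Z\le y^{1/4}$. We maintain a set $R\subset(S_Z+b)\cap[1,y]$ with at most $r$ points on every line. Initially $R$ is the whole set and, by (FL), $r$ is a constant multiple of $H\sigma(H)$. At each step put
\[
R'=R\cap(S_{2Z}+b),\qquad r'=r\Big(1-\frac1{1000\log Z}\Big).
\]
Go through the lines in a fixed order. Whenever a line $\Lambda$ has more than $r'$ undeleted points of $R'$, delete this set $D_\Lambda$ of points and put $\Lambda$ in a family $\FF$. The next step starts with $r'$ and what is left of $R'$. Thus $R$ depends only on $Q$, on $b\bmod P(Z)$, and on the $I_p$ with $p\le Z$.

The final $r$ has the required size with $c_0=1/1000$, and $r\ge H/\log^2y$ throughout. It suffices to show that $|\FF|\le Q/\log^4y$ at each step.

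Let $T=Z/\log^2y$. Fix for the moment $b$ and a union $E$ of at most $2T$ lines. For $p\in(Z,2Z]$, call $\alpha\bmod p$ \emph{poor} if the class $b+\alpha$ contains fewer than $Tr/(10Z)$ points of $R\cap E\cap(S_{p-1}+b)$. Call a random element of $I_p$ \emph{unlucky} if it is poor although at most $Z^{1/2}$ classes modulo $p$ are poor.

The range has $N$ random elements, where $Z/(2\log Z)\le N\ll Z/\log Z$. Half or more are unlucky with probability at most $2^N(2Z^{-1/2})^{N/2}\le e^{-Z/10}$. There are at most $e^{3\rho Z}y^{4T}\le e^{Z/20}$ choices of $b\bmod P(2Z)$ and $E$. Since $Z\ge\log^{20}y$, with probability $1-o(1)$ fewer than $N/2$ elements are unlucky for all $Q,Z,b,E$. Assume this.

Suppose $|\FF|>Q/\log^4y$. The $D_\Lambda$ are disjoint, so their union $D$ has $|D|\gg y/\log^6y$. By \eqref{LS}, all but $O(Z\log^6y)$ classes modulo primes $p\in(Z,2Z]$ contain at least $|D|/(2p)$ points of $D$.

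Keep each line of $\FF$ independently with probability $T/|\FF|$. Each of the classes just described meets the kept sets $D_\Lambda$ in at least $Tr/(5Z)\gg\log^6y$ points on average. It meets each $D_\Lambda$ at most once, as $H+1<p<Q$. By Chernoff's inequality there is a union $E$ of at most $2T$ lines of $\FF$ for which every such class contains at least $Tr/(10Z)$ points of $R'\cap E$.

For this $E$ there are $O(Z\log^6y)=O(Z^{13/10})$ poor classes. So only $O(Z^{4/5})$ primes have more than $Z^{1/2}$ of them, and at least $N/3$ random elements are not poor. Consequently
\[
|(R\setminus R')\cap E|\ge\frac N3\cdot\frac{Tr}{10Z}\ge\frac{Tr}{60\log Z}.
\]
But each line of $\FF$ has at most $r-r'$ points in $R\setminus R'$, so the left side is at most $Tr/(500\log Z)$. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Fix $b$, and write $M=\sigma(y)y$. By Lemma \ref{count}, the set $R$ of integers in $[1,y]$ lying outside $I_p+b$ for all $p\in\PP^*(y)$ has size $(1+O(\rho))M$. We bound what the other primes remove from it.

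\emph{Primes up to $z$.} These lie in $\PP_1\cap(y^{1/2},z]$ or $\PP_B\cap(y^{1-\eps},z]$. By Lemma \ref{lines}, summed over dyadic $H$, they remove
\[
\ll\frac y{\log^2y}+M\sum_H\frac{\rho+1_{H\le2y^\eps}}{\log H}\Big(\frac{\log H}{\log y}\Big)^{c_0}\ll(\rho+\eps^{c_0})M\ll\rho M.
\]

\emph{Primes $q\in\PP_1\cap(z,x]$.} By Lemma \ref{count} with $Y=\lceil y/q\rceil$ and $a=q$, each removes at most $(1+O(\rho))\sigma(Y)Y$ points. The total is at most
\[
(1+O(\rho))M\sum_{q\in\PP_1\cap(z,x]}\frac{\log y}{q\log(y/q)}\le(1+O(\rho))M\rho\log\frac{10}\delta=\Big(1-\rho\log\frac K{10}+O(\rho)\Big)M.
\]

\emph{Primes $q\in\PP_B\cap(z,x]$.} First discard each $v\in R$ for which $v+im\in R$ for some $1\le i<B$. Such a $v$ avoids an extra class modulo every $p\in\PP_1\cap(\sqrt{\log x},y^{1/2}]$. The upper bound sieve shows that only $o(M)$ points are discarded.

The prime $q$ removes the points $b+hq+im$ with $0\le i<B$. For each $h$ at most one of these remains in $R$. If one does, then $hq\in S_{\sqrt{\log x}}$, by the choice of $m$. Here $h$ lies in an interval of length at most $2Y$, where $Y=\lceil y/q\rceil\le(\log x)^{11}$. By (FL), $q$ removes $O(\sigma(Y)Y)$ points. The total is $\ll\rho_BM\log(10/\delta)\ll\rho M$.

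Altogether at least $(\log(K/10)-O(1))\rho M$ points of $[1,y]$ lie in $S_x+b$. This is positive once the absolute constant $K$ is large enough. Since $b$ was arbitrary, $J(x)<y$.
\end{proof}

\appendix
\section{Proof of the covering lemma}

Let $\mu_i$ be the law of $\mathbf e_i$. We choose $e_1,\dots,e_s$ in turn, while updating a mass $m_i(v)$ at each vertex. Write $m_i(A)=\prod_{v\in A}m_i(v)$. Start with $m_0(v)=1_{v\in\mathbf U}/\theta$.

At step $i$ put $Z_i=\sum_e\mu_i(e)m_{i-1}(e)$. Select $e_i=e$ with probability
\[
\frac{\mu_i(e)m_{i-1}(e)}{\max(Z_i,1+\eps)},
\]
and let $e_i=\emptyset$ with the remaining probability. Let $\pi_i(v)$ be the conditional probability that $v\in e_i$. Call $v$ \emph{active} if $0<m_{i-1}(v)\le\LL^3$, and set
\[
m_i(v)=m_{i-1}(v)\frac{1_{v\notin e_i}}{1-\pi_i(v)}\quad(v\text{ active}),\qquad m_i(v)=m_{i-1}(v)\quad\text{otherwise}.
\]
By induction all masses are at most $2\LL^3$, any product of $2k$ masses is at most $x^{o(1)}$, and $\pi_i(v)\le x^{-9/10+o(1)}$. Each sequence $m_i(v)$ is a martingale.

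\emph{Products are nearly martingales.} Let $A'$ be a set of at most $2k$ active vertices. By inclusion--exclusion, the conditional expectation of $\prod_{v\in A'}1_{v\notin e_i}/(1-\pi_i(v))$ is
\[
1+O\Big(x^{-9/5+o(1)}+x^{o(1)}\sum_{v\ne v'\in A'}\PR(v,v'\in\mathbf e_i)\Big).
\]
Now fix a separated set $A$ with $|A|\le2k$, and times $t_v\in[0,s]$. Apply the last estimate to each step of $\prod_{v\in A}m_{\min(i,t_v)}(v)$, and sum the errors using \eqref{sparse} and $s\le x$. With \eqref{indep} this gives
\begin{equation}\label{mart}
\E\prod_{v\in A}m_{t_v}(v)=\E\, m_0(A)+O(x^{-1/2})=1+O(\LL^{-18}).
\end{equation}

\emph{Two variance bounds.} Put $X(v)=\sum_i\sum_{e\ni v}\mu_i(e)m_{i-1}(e\setminus\{v\})$. We claim that
\begin{equation}\label{var}
\E(Z_i-1)^2\ll\LL^{-18},\qquad\E(X(v)-d(v))^2\ll d(v)^2\LL^{-18}.
\end{equation}
The first moments follow from \eqref{mart}. So do the terms $(e,e')$ of the second moments in which no element of $e$ is close to an element of $e'$, where for $X(v)$ we disregard $v$ itself. Given $e$, the other $e'$ have total measure at most $kx^{4/5}x^{-9/10}$, by the first or second part of \eqref{sparse} respectively. Each such term is at most $x^{o(1)}$. Since $d(v)\ge1/\LL$, their contribution is negligible, and \eqref{var} follows.

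\emph{Uncovered vertices.} Let $v\in\mathbf U$ lie in no $e_i$. Its mass is nondecreasing and at least $1$. By Markov's inequality, the expected number of $v$ with $m_s(v)>\LL^3$ is $O(|V|\LL^{-3})$.

Otherwise $v$ is active throughout. Let $X'(v)$ be the part of $X(v)$ coming from steps with $Z_i>1+\eps$. Then
\[
\theta\ge\frac1{m_0(v)}-\frac1{m_s(v)}=\sum_i\frac{\pi_i(v)}{m_{i-1}(v)}\ge\frac{X(v)-X'(v)}{1+\eps}.
\]
So either $X(v)<(1+2\eps)\theta$ or $X'(v)\ge\eps\theta$. By \eqref{deg} and \eqref{var}, the first alternative holds for $O(|V|\LL^{-18})$ vertices on average. The sum of $X'(v)$ over uncovered $v\in\mathbf U$ is at most $k\sum_iZ_i1_{Z_i>1+\eps}$, which has expectation $O(kx\LL^{-18})$ by \eqref{var}. So the second alternative holds for $O(x\LL^{-16})$ of them on average.

Thus $\E|\mathbf U\setminus\bigcup_ie_i|\ll x/\LL^2$, and some outcome is as required. \qed

\end{document}
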